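\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\newcommand{\p}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\DD}{{\cal D}}
\newcommand{\BB}{{\cal B}}
\newcommand{\EE}{{\cal E}}
\newcommand{\GG}{{\cal G}}
\newcommand{\KK}{{\cal K}}
\newcommand{\VV}{{\cal V}}
\newcommand{\OO}{{\cal O}}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\strela}{\rightharpoonup}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\numberwithin{equation}{section}
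\begin{document}
\title{Damped-driven KdV: mixing for the effective equation
and averaging uniformly in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
$$
\dot u-\nu u_{xx}+u_{xxx}-6uu_x=\sqrt\nu\,\eta(t,x)
$$
on the circle, with a smooth in $x$ and white in $t$ random force. We prove that
Kuksin's effective equation for this problem is mixing. As $\nu\to0$, it describes
the law of the KdV actions of a solution uniformly in $t\ge0$, and the law of the
solution itself uniformly in $t\ge\tau_*/\nu$, for any $\tau_*>0$. In particular,
the stationary measures have a unique inviscid limit. The force may be supported by
an arbitrarily short arc. The proof uses exponential bounds for derivatives of the
nonlinear Fourier transform. The polynomial bounds assumed in earlier works are
shown to be false.
\end{abstract}

\tableofcontents

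\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{kdv}
u_t-\nu u_{xx}+u_{xxx}-6uu_x=\sqrt\nu\,\frac{d}{dt}\sum_{j\ge1}\beta_j(t)\phi_j(x),
\qquad x\in S^1=\R/2\pi\Z,
\end{equation}
where $0<\nu\le1$ and $\beta_j$ are independent standard Wiener processes. Let $H^m$
be the Sobolev space of real functions with zero mean, $\|u\|_m=\|\p_x^mu\|_{L_2}$,
and let $H^\infty=\bigcap H^m$. We assume that $\phi_j\in H^\infty$ and that
\begin{itemize}
\item[(H1)] $\sum_j\|\phi_j\|_m^2<\infty$ for every $m$;
\item[(H2)] there is a non-empty open arc $\OO\subset S^1$ such that every $p\in H^0$,
orthogonal to all $\phi_j$, is constant on $\OO$.
\end{itemize}
In \cite{KP08,K10} the $\phi_j$ are non-zero multiples of the elements of the
trigonometric basis, so (H2) holds trivially. It also holds if the $\phi_j$ are
supported by $\OO$ and their span is dense among the zero-mean functions supported
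there. We set
$$
\BB=\sum_j\|\phi_j\|_0^2,\qquad b_n^2=\sum_j|\hat\phi_j(n)|^2\quad(n\ne0),
$$
where $\hat\phi(n)$ are the coefficients in the basis $e^{inx}/\sqrt{2\pi}$. Taking
$p=\cos nx$ in (H2) we see that all $b_n$ are positive.

The nonlinear Fourier transform $\Psi$ sends $u\in H^m$ to a complex sequence
$v=(v_1,v_2,\dots)$ in the space $h^m$, $|v|_m^2=\sum n^{1+2m}|v_n|^2$. The KdV flow
rotates each $v_n$ and preserves the actions $I_n=\frac12|v_n|^2$. The vector $I(v)$
belongs to the space $h^m_I$ with the norm $2\sum n^{1+2m}|I_n|$. The torus
$\T^\infty$ acts on $h^m$ by $(\Phi_\theta v)_n=e^{i\theta_n}v_n$.

Let $u^\nu(\tau)$ be a solution of \eqref{kdv}, written in the slow time $\tau=\nu t$.
Kuksin and Piatnitski \cite{KP08} showed that limit points of its actions as $\nu\to0$
satisfy an averaged equation. Kuksin \cite{K10} introduced the {\it effective equation},
see \eqref{eff} below. It is obtained by writing \eqref{kdv} in the $v$-variables,
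deleting the KdV vector field and averaging the rest over the rotations $\Phi_\theta$.
His main theorem says that on a fixed segment $0\le\tau\le T$ the actions of $u^\nu$
converge in law to those of a solution of the effective equation. He also showed that the
angles become uniformly distributed after a mollification in $\tau$.

For the stationary measures of \eqref{kdv} only convergence along subsequences was
obtained, see \cite[Theorem~4.4]{HK14}. As explained in the introduction to \cite{KP08},
what is missing is uniqueness of a stationary measure for the limiting equation.
Later it was proved that averaging is uniform in time {\it provided that} the effective
equation is mixing: in \cite{HK22} for perturbations of linear PDEs, and in \cite{HKP}
for finite-dimensional integrable systems. Mixing theorems for the forced KdV itself,
such as \cite{Gao,CXZZ}, deal with a fixed damping.

Our main result removes the restriction $\tau\le T$, the mollification and the
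subsequences. Denote by $d_X$ the dual-Lipschitz distance between measures on $X$, and
for a measure $\mu$ on $h^\infty=\bigcap h^m$ set
$\lan\mu\ran=\int_{\T^\infty}\Phi_\theta\circ\mu\,d\theta$.

\begin{thA}
Assume (H1), (H2). Let $u^\nu(0)=u_0\in H^\infty$, and let $v(\tau)$ be the solution of
the effective equation with $v(0)=\Psi(u_0)$. Then for every $m\ge0$ and $\tau_*>0$
\begin{align}
&\lim_{\nu\to0}\ \sup_{\tau\ge0}\
d_{h^m_I}\big(\DD I(\Psi(u^\nu(\tau))),\,\DD I(v(\tau))\big)=0,\label{A1}\\
&\lim_{\nu\to0}\ \sup_{\tau\ge\tau_*}\
d_{H^m}\big(\DD u^\nu(\tau),\,\Psi^{-1}\circ\lan\DD v(\tau)\ran\big)=0.\label{A2}
\end{align}
If $\mu^\nu$ are any stationary measures of \eqref{kdv} in $H^\infty$, then
$\mu^\nu\strela\Psi^{-1}\circ\mu^0$ as $\nu\to0$, where $\mu^0$ is the measure from
Theorem~B.
\end{thA}

For $u_0\ne0$ one cannot take $\tau_*=0$ in \eqref{A2}, since $\DD u^\nu(0)$ is a
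delta-measure. Theorem~A is proved in Section~\ref{s_unif}. Its main ingredient is the
following result, proved in Section~\ref{s_mix}.

\begin{thB}
Under (H1), (H2) the effective equation has a unique stationary measure $\mu^0$ in
$h^\infty$. This measure is invariant under all $\Phi_\theta$. For every $N$, a solution
with $v(0)=v_0\in h^\infty$ satisfies
\begin{equation}\label{B1}
d_{h^0}(\DD v(\tau),\mu^0)\le C_N(1+|v_0|_0^2)(1+\tau)^{-N}.
\end{equation}
If in addition $b_n\ge c\,e^{-|n|^\alpha}$ with some $c>0$, $0<\alpha<2$, then
\begin{equation}\label{B2}
\|\DD v(\tau)-\mu^0\|_{\rm var}\le C(1+|v_0|_0^2)e^{-c'\tau},\qquad c'>0.
\end{equation}
\end{thB}

A solution leaves every ball sooner or later, so to prove \eqref{B1} we need to control
derivatives of $\Psi$ at large $u$. The works \cite{KP08,K10} use polynomial bounds for
them. These bounds are left unproved in \cite[Section~2]{KP08} and are posed as a problem
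in \cite{HK14}. In the Appendix we show that they fail, and prove a substitute.

\begin{thC}
For every $k\ge1$ there is $C_k$ such that for all $u\in H^0$ and $v=\Psi(u)$
$$
\|d^k\Psi(u)\|_{H^0\to h^0}+\|d^k\Psi^{-1}(v)\|_{h^0\to H^0}\le e^{C_k(1+\|u\|_0)}.
$$
For no $m\ge0$ is $\|d\Psi(u)\|_{H^m\to h^m}$ bounded by a polynomial of $\|u\|_m$.
\end{thC}

The exponential bound suffices because $\|u^\nu(\tau)\|_0$ has Gaussian tails. In view of
Theorem~C we do not rely on the averaging theorems of \cite{KP08,K10}. In
Section~\ref{s_av} the main theorem of \cite{K10} is proved anew, in a stronger form and
without lifting solutions of the equation for actions.

Several ideas are borrowed. The effective equation, including the form of its dispersion
operator, is that of \cite{K10}. The interaction representation is standard when the
frequencies are constant \cite{KM}. The passage from mixing to uniform convergence follows
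\cite{HK22,HKP}. For couplings based on a feedback control and Girsanov's theorem see
\cite{Od,KS,BKS}. The growing gain which gives \eqref{B2} is in the spirit of \cite{LR},
and Lemma~\ref{l_fixed} uses the one-step Gaussian approximation of \cite{FP}. The
Appendix follows the construction of $\Psi$ in \cite{KaP}; sharper asymptotics for $\Psi$,
without explicit constants, are in \cite{KST}.

We obtain no rate in $\nu$, we do not treat forces with finitely many Fourier modes, and
we do not know if the mixing is exponential for all forces satisfying (H1), (H2).
\medskip

\noindent{\it Agreements.} Constants may depend on the force, but never on $\nu$. By $K(r)$
we denote various functions of the form $e^{C(1+r)}$. The spaces $h^m$ are regarded as real
Hilbert spaces, and $H^\infty,h^\infty$ as Fr\'echet spaces.

\noindent{\it Notations.} $\DD\xi$ is the law of $\xi$, $F\circ\mu$ is the image of a measure
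$\mu$, and $d\theta$ is the Haar measure on $\T^\infty$. Further,
$d_X(\mu,\mu')=\sup\int f\,d(\mu-\mu')$ over $f$ with $|f|\le1$, ${\rm Lip}\,f\le1$, and
$\|\mu-\mu'\|_{\rm var}=\sup_Q|\mu(Q)-\mu'(Q)|$. The set of finitely supported integer
sequences is $\Z_0^\infty$.

\section{Preliminaries}

\subsection{A priori estimates}

In the slow time equation \eqref{kdv} reads, with new Wiener processes,
$$
du=(\nu^{-1}V(u)+u_{xx})\,d\tau+\sum\phi_j\,d\beta_j,\qquad V(u)=-u_{xxx}+6uu_x.
$$
This semilinear parabolic equation is locally well posed in each $H^m$, $m\ge1$. By the next
lemma (cf.\ \cite[Section~1]{KP08}) it defines a Markov process in $H^\infty$.

\begin{lemma}\label{l_apr}
Let $\sigma=1/(2\BB)$. For any $m,k\ge1$ there are $C,c,k'>0$ such that
$$
\E e^{\sigma\|u(\tau)\|_0^2}\le e^{\sigma\|u_0\|_0^2}+C,\qquad
\E\sup_{\tau\le s\le\tau+1}\|u(s)\|_m^k\le C\big(1+e^{-c\tau}\|u_0\|_m^{k'}\big),
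\qquad\tau\ge0.
$$
\end{lemma}

\begin{proof}
The drift of $Y=e^{\sigma\|u\|_0^2}$ is at most $\sigma Y(\BB-\|u\|_0^2)\le-Y+C$. This gives
the first bound. KdV has an integral ${\cal J}_m$, equal to $\frac12\|u\|_m^2$ plus a linear
combination of terms $\int u^{(l_1)}\cdots u^{(l_r)}dx$ with $r\ge3$, $l_i\le m-1$,
$\sum l_i=2m+4-2r$. By the H\"older and Gagliardo--Nirenberg inequalities such a term is at
most $C\|u\|_m^a\|u\|_0^{r-a}$, where $a=(2m+3-\frac32r)/m<2$. After an integration by parts,
its derivative in the direction $u_{xx}$ is bounded in the same way through $\|u\|_{m+1}$,
with $a=(2m+5-\frac32r)/(m+1)<2$. So for large $N$ and $C_1$ the integral
$F={\cal J}_m+C_1(1+\|u\|_0^2)^N$ is comparable to $\|u\|_m^2+(1+\|u\|_0^2)^N$ and
satisfies, with some $\e>0$,
$$
dF(u)u_{xx}\le-cF+C,\quad |dF(u)\phi|\le CF^{1-\e}\|\phi\|_m,\quad
|d^2F(u)(\phi,\phi)|\le CF^{1-\e}\|\phi\|_m^2.
$$
Hence the drift of $F^k$ is at most $-c_kF^k+C_k$. It remains to apply the Gronwall and
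Burkholder inequalities.
\end{proof}

\subsection{The nonlinear Fourier transform and translations}

\begin{theorem}[\cite{KaP,KMMT}]\label{t_psi}
1) For each integer $m\ge0$ the map $\Psi:H^m\to h^m$ is an analytic diffeomorphism. Up to a
sign it transforms the form $(\p_x^{-1}\xi,\xi')_{L_2}$ to $\sum{\rm Im}\,\bar\xi_n\xi'_n$.

2) $|\Psi(u)|_0=\|u\|_0$.

3) In the $v$-variables KdV reads $\dot v_n=iW_n(v)v_n$. The real frequencies $W_n$ depend only
on $I(v)$ and are analytic on $h^0$. Near the origin
$W_n(v)=W_n(0)+c|v_n|^2+O(|v|_0^4)$, where $c\ne0$.
\end{theorem}

The Hamiltonian $\frac12\|u\|_0^2=\sum nI_n$ generates the translations $T_yu=u(\cdot+y)$.
So, replacing $\Psi$ by its complex conjugate if necessary,
\begin{equation}\label{transl}
\Psi(T_yu)=e^{iy\Lambda}\Psi(u),\qquad(\Lambda v)_n=nv_n.
\end{equation}
Let $v=\Psi(u)$. Differentiating \eqref{transl} we get $d\Psi(u)u_x=i\Lambda v$ and
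\begin{align}
d\Psi(u)u_{xx}&=-\Lambda^2v-d^2\Psi(u)(u_x,u_x),\label{id1}\\
i\Lambda\,d\Psi(u)\xi&=d\Psi(u)\xi_x+d^2\Psi(u)(u_x,\xi).\label{id2}
\end{align}
Similarly, $(i\Lambda)^mv$ is a combination of terms $d^r\Psi(u)(u^{(l_1)},\dots,u^{(l_r)})$ with
$\sum l_i=m$, and $\prod\|u\|_{l_i}\le\|u\|_m\|u\|_0^{r-1}$. The same applies to $\Psi^{-1}$.
So by Theorem~C, for each $m$,
\begin{equation}\label{norms}
|v|_m\le K(|v|_0)\|u\|_m,\qquad\|u\|_m\le K(|v|_0)|v|_m.
\end{equation}

\subsection{The perturbed equation in the $v$-variables}

By the It\^o formula and \eqref{id1}, the process $v^\nu=\Psi(u^\nu)$ satisfies
\begin{equation}\label{veq}
dv=\big(i\nu^{-1}W(v)v-\Lambda^2v+Q(v)\big)d\tau+\sum_jB_j(v)\,d\beta_j,
\end{equation}
where $(Wv)_n=W_nv_n$ and, with $u=\Psi^{-1}(v)$,
$$
Q(v)=-d^2\Psi(u)(u_x,u_x)+\tfrac12\sum_jd^2\Psi(u)(\phi_j,\phi_j),\qquad B_j(v)=d\Psi(u)\phi_j.
$$
Here $u_x=d\Psi^{-1}(v)i\Lambda v$. So Theorem~C implies that for $w=v-v'$ and
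$K=K(|v|_0\vee|v'|_0)$
\begin{equation}\label{lip}
\begin{split}
&|Q(v)|_0\le K(1+|v|_1^2),\qquad\sum|B_j(v)|_0^2\le K,\qquad
\sum|B_j(v)-B_j(v')|_0^2\le K|w|_0^2,\\
&|Q(v)-Q(v')|_0\le K(1+|v|_1^2+|v'|_1^2)|w|_0+K(|v|_1+|v'|_1)|w|_1.
\end{split}
\end{equation}

\section{The effective equation}

Denote $Q^\theta(v)=\Phi_{-\theta}Q(\Phi_\theta v)$ and
$B_j^\theta(v)=\Phi_{-\theta}B_j(\Phi_\theta v)$. Let ${\cal Z}=L_2(\N\times\T^\infty)$, and let
$\bb$ be a cylindrical Wiener process in $\cal Z$. The effective equation of \cite{K10} is
\begin{equation}\label{eff}
dv=\big(-\Lambda^2v+\bar Q(v)\big)d\tau+\bar B(v)\,d\bb,
\end{equation}
$$
\bar Q(v)=\int Q^\theta(v)\,d\theta,\qquad
\bar B(v)z=\sum_j\int B_j^\theta(v)z(j,\theta)\,d\theta.
$$
The map $\bar Q$ and the Hilbert--Schmidt operator $\bar B(v):{\cal Z}\to h^0$ satisfy the
analogue of \eqref{lip}. Thus $\bar Q:h^1\to h^0$ is Lipschitz on bounded sets. By
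\eqref{id2}, so is $\bar B$, as a map from $h^1$ to the Hilbert--Schmidt operators
${\cal Z}\to h^1$. Since $\|e^{-\tau\Lambda^2}\|_{h^0\to h^1}\le\tau^{-1/2}$, the usual
contraction argument with truncated coefficients \cite[Chapter~7]{DZ} gives a unique maximal
solution $v(\tau;v_0)$, continuous in $h^1$. It is unique in law and strongly Markov. The generator
commutes with the rotations, so
\begin{equation}\label{equiv}
\DD v(\tau;\Phi_\theta v_0)=\Phi_\theta\circ\DD v(\tau;v_0).
\end{equation}
For $v_0\in h^\infty$ the solution is global and stays in $h^\infty$, see Theorem~\ref{t_av}.

Set $u_\theta=\Psi^{-1}(\Phi_\theta v)$. Adjoints are taken with respect to the scalar
products of $H^0$, $h^0$ and $\cal Z$.

\begin{lemma}\label{l_inj}
Let $v,w\in h^0$ and $p_\theta=d\Psi(u_\theta)^*\Phi_\theta w$. Then
\begin{equation}\label{Bw}
|\bar B(v)^*w|^2=\int\sum_{n\ne0}b_n^2|\hat p_\theta(n)|^2\,d\theta.
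\end{equation}
In particular, $\bar B(v)^*$ is injective. If $w=v$, then $p_\theta=u_\theta$.
\end{lemma}

\begin{proof}
The left-hand side is $\int\sum_j(p_\theta,\phi_j)^2d\theta$. By \eqref{transl}, the shift of
$\theta$ by $(y,2y,3y,\dots)$ replaces $p_\theta$ with $T_yp_\theta$. Averaging in $y$ we get
\eqref{Bw}. The injectivity follows since $b_n>0$ and $d\Psi$ is invertible. To get the last
assertion we differentiate the identity $|\Psi(u)|_0^2=\|u\|_0^2$.
\end{proof}

The same identity, differentiated once and twice, shows that smooth solutions of \eqref{eff} satisfy
\begin{equation}\label{energy}
d|v|_0^2=(\BB-2\EE(v))\,d\tau+2(\bar B(v)^*v,d\bb),\qquad\EE(v):=\int\|u_\theta\|_1^2\,d\theta.
\end{equation}
By \eqref{norms} and Lemma~\ref{l_inj},
\begin{equation}\label{EE}
|v|_0^2\le\EE(v),\qquad|v|_1^2\le K(|v|_0)\EE(v),\qquad|\bar B(v)^*v|^2\le\BB|v|_0^2.
\end{equation}

\section{Averaging on finite time-intervals}\label{s_av}

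\subsection{Generic points}

Let $\GG$ be the countable family formed by the functions $k\cdot W$, $0\ne k\in\Z_0^\infty$, and
all their partial derivatives in $v_n,\bar v_n$, $n\ge1$, of all orders. Every $g\in\GG$ is real-analytic on
$h^0$ and satisfies
\begin{equation}\label{cov}
g(\Phi_\theta v)=e^{il\cdot\theta}g(v)\quad\text{with some }l=l(g)\in\Z_0^\infty.
\end{equation}
We call a point $v$ {\it generic} if for every $g\in\GG$ the equality $g(v)=0$ implies that
$dg(v)=0$. If $g\in\GG$ vanishes at a generic point, then by induction so does its Taylor series,
and $g\equiv0$. By item 3) of Theorem~\ref{t_psi} the function $k\cdot W$ is not constant. So at a
generic point
\begin{equation}\label{nonres}
k\cdot W(v)\ne0\quad\text{and}\quad d(k\cdot W)(v)\ne0\qquad\text{for all }k\ne0.
\end{equation}

\begin{lemma}\label{l_obs}
Let $g\in\GG$, $v\in h^\infty$ and $g(v)=0$. Assume that
$dg(v)B_j^{\theta_0+tW(v)}(v)=0$ for some $\theta_0$, all $j$ and all $t\in\R$. Then $dg(v)=0$.
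\end{lemma}

\begin{proof}
By \eqref{cov} we may replace $v$ with $\Phi_{\theta_0}v$ and assume that $\theta_0=0$. Let
$u(t)=\Psi^{-1}(\Phi_{tW(v)}v)$ be the corresponding smooth solution of KdV. Set
$\tilde g=g\circ\Psi$ and $p(t)=e^{-itl\cdot W(v)}\nabla\tilde g(u(t))$. By \eqref{cov} the
assumption means that $p(t)$ is orthogonal to all $\phi_j$. So $p_x=0$ on $\R\times\OO$.

Due to \eqref{transl} and \eqref{cov},
$T_y\nabla\tilde g(u)=e^{-iy\sum nl_n}\nabla\tilde g(T_yu)$. For $u\in H^\infty$ the right-hand
side is smooth in $y$, whence $p$ is a continuous curve of smooth functions. Differentiate the identity
$d\tilde g(u)V(u)=i(l\cdot W)\tilde g(u)$ at $u(t)$ in a direction $\xi\in H^\infty$. Since
$\tilde g(u(t))=0$, we obtain $\frac d{dt}(p,\xi)=-(p,dV(u)\xi)$. Hence $z=p_x$ satisfies
$$
z_t+z_{xxx}-6(uz)_x=0.
$$
By the unique continuation theorem of Saut and Scheurer \cite{SS}, a smooth solution of an equation
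$z_t+z_{xxx}+r_1z_x+r_0z=0$ with smooth coefficients, which vanishes on $\R\times\OO$, vanishes
identically. So $p_x\equiv0$, and $p\equiv0$ as $p$ has zero mean.
\end{proof}

\subsection{The interaction representation}

We remove the fast rotation from \eqref{veq} by setting
$$
\Theta^\nu(\tau)=\nu^{-1}\int_0^\tau W(v^\nu(s))\,ds\in\T^\infty,\qquad
a^\nu=\Phi_{-\Theta^\nu}v^\nu.
$$
Then $I(a^\nu)=I(v^\nu)$ and
\begin{equation}\label{aeq}
da^\nu=\big(-\Lambda^2a^\nu+Q^{\Theta^\nu}(a^\nu)\big)d\tau+\sum_jB_j^{\Theta^\nu}(a^\nu)\,d\beta_j.
\end{equation}
Below $\nu\to0$ along a sequence.

\begin{theorem}\label{t_av}
Let $u^\nu(0)\to u_0$ in $H^\infty$ and $v_0=\Psi(u_0)$. Then $v(\cdot;v_0)$ is global and continuous in
$h^\infty$, and $\DD a^\nu(\cdot)\strela\DD v(\cdot;v_0)$ in $C([0,T],h^\infty)$ for every $T$.
\end{theorem}

\begin{proof}
{\bf Step 1.} {\it Tightness.}
By Lemma~\ref{l_apr} and \eqref{norms}, $\sup_{\tau\le T}|a^\nu|_m$ is bounded in probability for
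each $m$. All moments of $|a^\nu(\tau)|_m$ and of $K(|a^\nu(\tau)|_0)$ are bounded, so
$\E|a^\nu(\tau)-a^\nu(s)|_0^4\le C|\tau-s|^2$ by \eqref{lip}. By interpolation the laws of
$a^\nu$ are tight in $C([0,T],h^\infty)$.

Consider the random measures $\Pi^\nu=d\tau\,\delta_{\Theta^\nu(\tau)}(d\theta)$ on the compact
space $[0,T]\times\T^\infty$. Let $(a,\Pi)$ be a limit in law of $(a^\nu,\Pi^\nu)$ along a subsequence.
Then $\Pi=d\tau\,\pi_\tau(d\theta)$, where $\pi_\tau$ are probability measures. For a continuous $F$ the integral
$\int_{\{s\le\tau\}}F(s,a(s),\theta)\,d\Pi$ is a continuous functional of $(a,\Pi)$.
\smallskip

{\bf Step 2.} {\it Invariance of $\pi_\tau$.}
For $\zeta\in C_0^\infty(0,T)$ and $k\in\Z_0^\infty$,
\begin{equation}\label{parts}
\int\zeta(\tau)\,k\cdot W(a^\nu)\,e^{ik\cdot\Theta^\nu}d\tau
=i\nu\int\zeta'(\tau)e^{ik\cdot\Theta^\nu}d\tau\to0.
\end{equation}
So a.s., for almost every $\tau$,
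\begin{equation}\label{inv}
k\cdot W(a(\tau))\int e^{ik\cdot\theta}\pi_\tau(d\theta)=0\qquad\forall\,k.
\end{equation}
That is, $\pi_\tau$ is invariant under the shifts by $tW(a(\tau))$, $t\in\R$.
\smallskip

{\bf Step 3.} {\it Absence of resonances.}
Let $g$ be the real or imaginary part of a function from $\GG$. Set
\begin{equation}\label{qg}
q_g(a,\theta)=\sum_j\big(dg(a)B_j^\theta(a)\big)^2.
\end{equation}
Take $\chi\in C_0^\infty(\R)$, $\chi\ge0$, $\chi(0)=1$, and define $f_\delta$ by
$f_\delta''=\chi(\cdot/\delta)$, $f_\delta(0)=f_\delta'(0)=0$. Then $|f'_\delta|\le C\delta$.
Apply the It\^o formula to $f_\delta(g(a^\nu))$ till the exit of $a^\nu$ from the ball
$\{|a|_2\le\rho\}$. This ball is compact in $h^0$, so $g$, $dg$ and $d^2g$ are bounded on it. We
find that for any $\e>0$
$$
\PP\Big\{\int\chi(g(a^\nu)/\delta)\,q_g(a^\nu,\theta)\,d\Pi^\nu>\e\Big\}
\le C_\rho\delta/\e+\sup_\nu\PP\Big\{\sup_{\tau\le T}|a^\nu|_2\ge\rho\Big\}.
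$$
The same bound holds for $(a,\Pi)$. Letting $\delta\to0$ and then $\rho\to\infty$ we see that
the integral of $q_g\,d\Pi$ over the set $\{g(a(\tau))=0\}$ vanishes a.s.

Thus a.s., for almost every $\tau$ and each $g\in\GG$ with $g(a(\tau))=0$, we have
$dg(a(\tau))B_j^\theta(a(\tau))=0$ for all $j$ and all $\theta\in{\rm supp}\,\pi_\tau$. By
Step~2 and Lemma~\ref{l_obs} the point $a(\tau)$ is generic. Now \eqref{nonres} and \eqref{inv}
imply that $\Pi=d\tau\,d\theta$.
\smallskip

{\bf Step 4.} {\it The limiting equation.}
Let $F$ be a smooth compactly supported function of finitely many coordinates, and let $L^\theta$ be the
generator of \eqref{aeq} with $\Theta^\nu$ frozen at $\theta$. The martingales
$F(a^\nu(\tau))-\int_{\{s\le\tau\}}L^\theta F(a^\nu(s))\,d\Pi^\nu$ are bounded in $L_2$. Hence
$F(a(\tau))-\int_0^\tau\!\int L^\theta F(a(s))\,d\theta\,ds$ is a martingale for the filtration of
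$a$. This is the martingale problem for \eqref{eff}. So $a$ is a weak solution of \eqref{eff}
(see \cite[Section~8.2]{DZ}), and the uniqueness in law implies the theorem.
\end{proof}

Denote $\VV(v)=e^{\sigma|v|_0^2}$. Passing to the limit in Lemma~\ref{l_apr} and \eqref{norms} we get
\begin{equation}\label{vest}
\E\VV(v(\tau;v_0))\le\VV(v_0)+C,\qquad\sup_{\tau\ge0}\E|v(\tau;v_0)|_m<\infty\quad\forall\,m.
\end{equation}
Also, $\sup_{\tau\le1}|v(\tau;v_0)|_1$ is bounded in probability, uniformly in $v_0\in h^\infty$
from any ball of $h^1$.

\section{Limiting distribution of the angles}

For a real function $g$ we denote
$\bar q_g(v)=\int q_g(v,\theta)\,d\theta=|\bar B(v)^*\nabla g(v)|^2$, see \eqref{qg}. By
Lemma~\ref{l_inj}, $\bar q_g(v)>0$ if $dg(v)\ne0$.

\begin{lemma}\label{l_fixed}
For every $v_0\in h^\infty$ and every $\tau>0$ the point $v(\tau;v_0)$ is a.s.\ generic.
\end{lemma}

\begin{proof}
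Let $g$ be the real or imaginary part of a function from $\GG$. By the It\^o formula and the
continuity of trajectories, as $\ell\to0$,
$$
g(v(\tau))=g(v(\tau-\ell))+\sqrt{\ell\,\bar q_g(v(\tau-\ell))}\;\xi_\ell+o(\sqrt\ell)
$$
in probability, where $\xi_\ell$ is a standard normal variable, independent of $v(\tau-\ell)$.
Hence $\PP\{g(v(\tau))=0,\ \bar q_g(v(\tau))>c\}\le C\e/\sqrt c$ for all $\e,c>0$. So a.s.\ the
equality $g(v(\tau))=0$ implies that $dg(v(\tau))=0$.
\end{proof}

\begin{theorem}\label{t_ang}
In the setting of Theorem~\ref{t_av} let $\tau_\nu\to\tau\in(0,\infty)$. Then
$$
\DD\big(a^\nu(\tau_\nu),\Theta^\nu(\tau_\nu)\big)\strela\DD v(\tau;v_0)\times d\theta
\quad\text{in }h^\infty\times\T^\infty.
$$
Consequently, $\DD v^\nu(\tau_\nu)\strela\lan\DD v(\tau;v_0)\ran$ in $h^\infty$.
\end{theorem}

\begin{proof}
It suffices to show that $E_\nu:=\E F(a^\nu(\tau_\nu))e^{ik\cdot\Theta^\nu(\tau_\nu)}\to0$ for
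$k\ne0$ and for a Lipschitz function $F$ on $h^0$, $|F|\le1$. Fix $A>0$ and denote
$$
g=k\cdot W,\qquad\ell=A\nu^{2/3},\qquad s_0=\tau_\nu-\ell.
$$
Integrating by parts we have
$$
k\cdot\Theta^\nu(\tau_\nu)=k\cdot\Theta^\nu(s_0)+\nu^{-1}\ell\,g(a^\nu(s_0))
+\nu^{-1}\int_{s_0}^{\tau_\nu}(\tau_\nu-s)\,d\big(g(a^\nu(s))\big).
$$
The drift contributes to the last term $O(\ell^2/\nu)=o(1)$ in probability. The remaining part is
the final value of a local martingale $M$, $M_{s_0}=0$, with
$$
\lan M\ran_{\tau_\nu}=A^3\int_0^1(1-s)^2q_g\big(a^\nu(s_0+\ell s),\Theta^\nu(s_0+\ell s)\big)\,ds.
$$
So $E_\nu=\E\,Xe^{iM_{\tau_\nu}}+o(1)$, where $|X|\le1$ and $X$ is determined by the past up to
time $s_0$.

The curves $s\mapsto a^\nu(s_0+\ell s)$, $0\le s\le1$, converge in law to the constant $v(\tau)$.
Consider them jointly with the measures $ds\,\delta_{\Theta^\nu(s_0+\ell s)}$. In the variable $s$
relation \eqref{parts} holds with $\nu$ replaced by $\nu/\ell\to0$. By Lemma~\ref{l_fixed} and
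\eqref{nonres}, any limit of these measures is $ds\,d\theta$. Therefore
$$
\lan M\ran_{\tau_\nu}-Y\to0\ \text{ in probability},\qquad Y:=\tfrac13A^3\bar q_g(a^\nu(s_0)).
$$
Let $\tilde M$ be $M$, stopped when $\lan M\ran=Y+1$. Then
$\exp(i\tilde M+\frac12\lan\tilde M\ran-\frac12Y)$ is a martingale, bounded by $e^{1/2}$. Its
initial value is $e^{-Y/2}$, and its final value is $e^{iM_{\tau_\nu}}+o(1)$ in probability. Hence
$$
\limsup_{\nu\to0}|E_\nu|\le\E\exp\big(-\tfrac16A^3\bar q_g(v(\tau))\big).
$$
By Lemma~\ref{l_fixed} and \eqref{nonres}, $\bar q_g(v(\tau))>0$ a.s. It remains to let $A\to\infty$.
\end{proof}

\section{Mixing for the effective equation}\label{s_mix}

All initial data in this section belong to $h^\infty$.

\subsection{Coupling of close solutions}

Let $v=v(\cdot;v_0)$, and let $v'$ solve the controlled equation
\begin{equation}\label{contr}
\begin{split}
&dv'=(-\Lambda^2v'+\bar Q(v'))\,d\tau+\bar B(v')(d\bb+\xi\,d\tau),\qquad v'(0)=v'_0,\\
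&\xi=\gamma\bar B(v')^*w,\qquad w=v-v'.
\end{split}
\end{equation}
Here the gain $\gamma=\gamma(\tau,v')\ge0$ is locally Lipschitz, and the control $\xi$ is switched off
at a stopping time $\vk$. A local solution exists for the same reason as for \eqref{eff}. We will
choose $\vk$ so that $\int_0^\vk|\xi|^2d\tau\le\e^2$ with a non-random $\e$. Then by Girsanov's
theorem $v'$ solves \eqref{eff} under an equivalent probability, so it is global. By Pinsker's
inequality,
\begin{equation}\label{girs}
\|\DD v'(\cdot)-\DD v(\cdot;v'_0)\|_{\rm var}\le\e.
\end{equation}
Due to \eqref{lip} and Young's inequality there is a function $\KK(v)=K(|v|_0)(1+|v|_1^2)$, which
we now fix, such that while $\tau<\vk$ and $|w|_0\le1$, the drift of $|w|_0^2$ is at most
\begin{equation}\label{drift}
-|w|_1^2-\gamma|\bar B(v')^*w|^2+\big(\KK(v)+\KK(v')\big)|w|_0^2.
\end{equation}

\begin{lemma}\label{l_K}
There is $\bar C$ such that for all $N\in\N$ and $L>0$
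$$
\PP\Big\{\int_0^\tau\KK(v(s;v_0))\,ds>\bar C\tau+L\ \text{ for some }\tau\Big\}\le C_N\VV(v_0)L^{-N}.
$$
\end{lemma}

\begin{proof}
Let $r=|v|_0^2$ and $F=\exp(A\sqrt{1+r})$. By \eqref{energy} and \eqref{EE} the drift of $F$ is at most
$$
F\big(C_A-A(1+r)^{-1/2}\EE\big)\le C'_A-\tfrac12A(1+r)^{-1/2}F\,\EE.
$$
By \eqref{EE}, for large $A$ this is at most $\bar C-1-\KK(v)$ with a suitable $\bar C$. So
$$
\int_0^\tau\KK\,ds\le F(v_0)+(\bar C-1)\tau+M_\tau,
$$
where $M$ is a martingale and $d\lan M\ran\le CF^2d\tau$. Since $F^{2N}\le C_N\VV$, the lemma is trivial
if $F(v_0)>L/2$. Otherwise on the event in question $M_\tau>\tau+L/2$ for some $\tau$. Then
$\sup_{s\le2^jL}|M_s|>2^{j-1}L$ for some $j\ge0$. By \eqref{vest} and Burkholder's inequality,
$\E\sup_{s\le T}|M_s|^{2N}\le C_N\VV(v_0)T^N$. We apply Chebyshev's inequality and sum in $j$.
\end{proof}

\begin{lemma}\label{l_sq}
Let $|v_0-v'_0|_0\le e^{-L}$, $L\ge1$. For any $\tau\ge0$ there are random vectors $X,X'$,
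distributed as $v(\tau;v_0)$ and $v(\tau;v'_0)$, such that for all $N$
$$
\PP\{|X-X'|_0>e^{-L/2-\tau}\}\le C_N\big(\VV(v_0)+\VV(v'_0)\big)L^{-N}.
$$
\end{lemma}

\begin{proof}
Let $\lambda=3\bar C+2$. The set of pairs $(v',w)$ with $|v'|_1^2\le\lambda$, $|w|_0=1$,
$|w|_1^2\le\lambda$ is compact in $h^0\times h^0$. By Lemma~\ref{l_inj} the continuous function
$|\bar B(v')^*w|$ is positive on it. So there is $\gamma_0$ such that
$$
|w|_1^2+\gamma_0|\bar B(v')^*w|^2\ge\lambda|w|_0^2\qquad\text{for all $w$, if }|v'|_1^2\le\lambda.
$$
In \eqref{contr} take $\gamma=\gamma_0\chi(|v'|_0)$, where $\chi\ge0$ is Lipschitz, compactly
supported and equals 1 on $[0,\sqrt\lambda]$. Let $\vk$ be the first time when
$|w(\tau)|_0=e^{-L/2-\tau}$. Before that time $|\xi|\le Ce^{-L/2-\tau}$, so \eqref{girs} holds with
$\e=Ce^{-L/2}$.

If $|v'|_1^2>\lambda$, then $\KK(v')>\lambda$. So \eqref{drift} is always at most
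$(-\lambda+\KK(v)+2\KK(v'))|w|_0^2$. Hence the process
$$
|w(\tau)|_0^2\exp\Big(\lambda\tau-\int_0^\tau(\KK(v)+2\KK(v'))\,ds\Big),
$$
stopped at $\vk$, is a non-negative supermartingale. It exceeds $e^{-3L/2}$ with probability at most
$e^{-L/2}$. Apply Lemma~\ref{l_K} with $L/8$ in place of $L$ to $v$ and, using \eqref{girs}, to $v'$.
We see that outside an event of probability at most $C_N(\VV(v_0)+\VV(v'_0))L^{-N}$ the bound
$|w(\tau)|_0^2\le e^{-9L/8-2\tau}$ holds for all $\tau\le\vk$. There $\vk=\infty$. Now take
$X=v(\tau)$, and let $X'$ be maximally coupled with $v'(\tau)$.
\end{proof}

\subsection{Recurrence}

For $0<\delta\le\frac14$ denote
$$
{\bf B}_\delta=\{(v,v'):\ |v|_0^2+|v'|_0^2\le\delta^2,\ \ \EE(v)+\EE(v')\le\BB+1\}.
$$
By \eqref{EE} these sets are bounded in $h^1\times h^1$, uniformly in $\delta$.

\begin{lemma}\label{l_rec}
The first time $\varsigma$ when a pair of independent solutions $(v,v')$ of \eqref{eff} belongs to
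${\bf B}_\delta$ satisfies $\E e^{c\varsigma}\le C(1+|v_0|_0^2+|v'_0|_0^2)$, where $c,C>0$ depend on $\delta$.
\end{lemma}

\begin{proof}
Let $r=|v|_0^2+|v'|_0^2$, $E=\EE(v)+\EE(v')$ and $D=|\bar B(v)^*v|^2+|\bar B(v')^*v'|^2$. Choose
$\gamma>0$ such that $n^2+\gamma b_n^2\ge(\BB+1)\delta^{-2}$ for all $n\ne0$. By Lemma~\ref{l_inj},
$E+\gamma D\ge(\BB+1)\delta^{-2}r$. So $E+\gamma D\ge\BB+1$ outside ${\bf B}_\delta$. There, by
\eqref{energy}, the drift of $F=1+r+A(1-e^{-\gamma r})$ is
$$
2(\BB-E)+2A\gamma e^{-\gamma r}(\BB-E-\gamma D)\le2(\BB-r)-2A\gamma e^{-\gamma r}.
$$
For large $A$ this is at most $-(1+r)\le-cF$. Thus $e^{c\tau}F$, stopped at $\varsigma$, is a
supermartingale. Since $F\ge1$, the assertion follows.
\end{proof}

\subsection{Proof of Theorem B}

{\bf Step 1.} {\it Estimate \eqref{B1}.}
Fix $\delta$ so small that for $(v_0,v'_0)\in{\bf B}_\delta$ Lemma~\ref{l_sq} gives
$\PP\{|X-X'|_0>e^{-\tau}\}\le\frac12$. Let $|f|\le1$, ${\rm Lip}\,f\le1$ on $h^0$. Denote
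$f_s(v_0)=\E f(v(s;v_0))$ and
$$
\Omega(\tau)=\sup\{|f_s(v_0)-f_s(v'_0)|:\ s\ge\tau,\ (v_0,v'_0)\in{\bf B}_\delta\}\le2.
$$
Let $T\ge1$. By Lemma~\ref{l_rec} and the strong Markov property, for all $v_0,v'_0$
\begin{equation}\label{far}
|f_s(v_0)-f_s(v'_0)|\le\Omega(\tau)+C(1+|v_0|_0^2+|v'_0|_0^2)e^{-cT}\quad\text{if }s\ge\tau+T.
\end{equation}
By Lemma~\ref{l_sq}, for all $s\ge0$
\begin{equation}\label{near}
|f_s(v_0)-f_s(v'_0)|\le C_N(\VV(v_0)+\VV(v'_0))T^{-N}\quad\text{if }|v_0-v'_0|_0\le e^{-T}.
\end{equation}
Let $(v_0,v'_0)\in{\bf B}_\delta$ and $s\ge\tau+T$. Take $X,X'$ from Lemma~\ref{l_sq} at time $T$.
Then $f_{s+T}(v_0)-f_{s+T}(v'_0)=\E(f_s(X)-f_s(X'))$. We use \eqref{near} where
$|X-X'|_0\le e^{-T}$, and \eqref{far} on the complement. In view of \eqref{vest} this gives
$$
\Omega(\tau+2T)\le\tfrac12\Omega(\tau)+C_NT^{-N}.
$$
Iterating $[\sqrt\tau]$ times with $T=\sqrt\tau/2$ we find that $\Omega$ decays faster than any power.
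By \eqref{far},
$$
|f_\tau(v_0)-f_\tau(v'_0)|\le C_N(1+|v_0|_0^2+|v'_0|_0^2)(1+\tau)^{-N}\qquad\forall\,N.
$$
Integrate this in $v'_0$ against $\DD v(s;v_0)$, noting that $\E|v(s;v_0)|_0^2\le|v_0|_0^2+\BB$ by
\eqref{energy}. We see that $\DD v(\tau;v_0)$ converges to a measure $\mu^0$, independent of $v_0$, and
that \eqref{B1} holds. By \eqref{vest} the convergence holds in $h^\infty$. The functions $f_s$ are
continuous by \eqref{near}, so $\mu^0$ is stationary. It is the only stationary measure due to
\eqref{B1}, and it is rotation invariant due to \eqref{equiv}.
\smallskip

{\bf Step 2.} {\it Exact coupling.}
Now let $b_n\ge ce^{-|n|^\alpha}$. Choose $\rho$, independent of $\delta$, such that for
$(v_0,v'_0)\in{\bf B}_\delta$ each of the two solutions of \eqref{eff} satisfies
$\sup_{\tau\le1}|v|_1<\rho$ with probability at least $9/10$.

Let $|v'|_1\le\rho$, and let $p_\theta$ correspond to $(v',w)$ as in Lemma~\ref{l_inj}. By Theorem~C,
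$|w|_0\le C\|p_\theta\|_0$. By \eqref{id2}, $|(p_\theta,\xi_x)|\le C|w|_1\|\xi\|_0$, that is,
$\|p_\theta\|_1\le C|w|_1$. So if $|w|_1^2\le\lambda|w|_0^2$, then at least half of
$\|p_\theta\|_0^2$ is carried by the modes $|n|\le C\sqrt\lambda$. By \eqref{Bw}, for all $w$ and all
$\lambda\ge1$,
$$
|w|_1^2+\gamma(\lambda)|\bar B(v')^*w|^2\ge\lambda|w|_0^2,\qquad\gamma(\lambda)=\exp(C\lambda^{\alpha/2}).
$$
Take $\lambda(\tau)=(1-\tau)^{-\kappa}$, where $\kappa\alpha/2<\kappa-1$, and let
$\Sigma(\tau)=\int_0^\tau\lambda\,ds$. Then $\Sigma(1)=\infty$ and
$\int_0^1\gamma(\lambda(\tau))^2e^{-\Sigma(\tau)}d\tau<\infty$.

Consider \eqref{contr} on $[0,1)$ with $\gamma=\gamma(\lambda(\tau))$ and $(v_0,v'_0)\in{\bf B}_\delta$. Let
$\vk\le1$ be the first time when $|v|_1\vee|v'|_1=\rho$ or $e^{\Sigma}|w|_0^2=\delta$ ($\vk=1$ if
there is none). Then \eqref{girs} holds with $\e=C\sqrt\delta$, and $v'$ is continuous at $\tau=1$. By
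\eqref{drift} the process $e^{\Sigma-C\tau}|w|_0^2$, stopped at $\vk$, is a supermartingale. Its initial
value is at most $2\delta^2$. Hence $\PP\{\vk<1\}\le\frac15+C\sqrt\delta$. If $\vk=1$, then $v(1)=v'(1)$.
So for small $\delta$
$$
\|\DD v(1;v_0)-\DD v(1;v'_0)\|_{\rm var}\le\tfrac12,\qquad(v_0,v'_0)\in{\bf B}_\delta.
$$

{\bf Step 3.} {\it Estimate \eqref{B2}.}
Run two solutions independently until they enter ${\bf B}_\delta$. Then couple them so that one unit of
time later they coincide with probability at least $\frac12$. If they do, keep them equal. If not,
run them independently until they return to ${\bf B}_\delta$, and repeat. Let $\ell$ be the duration of
one attempt together with the return after it. By Lemma~\ref{l_rec}, $\E e^{c\ell}\le C$, uniformly in the
starting point in ${\bf B}_\delta$. By H\"older's inequality,
$\E(e^{c'\ell};\ \text{failure})\le\frac34$ for a small $c'>0$. Summing over the number of attempts, we
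see that the meeting time $\varsigma_*$ satisfies $\E e^{c'\varsigma_*}\le C(1+|v_0|_0^2+|v'_0|_0^2)$.
Integration in $v'_0$ against $\mu^0$ gives \eqref{B2}. \qed

\section{Convergence uniformly in time}\label{s_unif}

Here we prove Theorem~A. It suffices to show that the distances in \eqref{A1} and \eqref{A2} go to zero
along any sequence $(\nu,\tau_\nu)$ such that $\nu\to0$ and $\tau_\nu\to\tau\le\infty$; in the case of
\eqref{A2}, $\tau>0$. For $\tau<\infty$ this follows from Theorems~\ref{t_av} and~\ref{t_ang}.

Let $\tau=\infty$ and fix $T>0$. By Lemma~\ref{l_apr} the laws of $v^\nu(\tau_\nu-T)$ are tight in
$h^\infty$. Along a subsequence they converge to a measure $m_T$ with $\int|v|_0^2\,dm_T\le C$, where $C$ is
independent of $T$. Theorem~\ref{t_ang} holds for every convergent sequence of initial data. So the Markov
property and Skorokhod's representation imply that along this subsequence
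$$
\DD v^\nu(\tau_\nu)\strela\int\lan\DD v(T;v_0)\ran\,m_T(dv_0).
$$
The rotations are isometries and preserve $\mu^0$. Hence, by \eqref{B1}, the limit is within $C/T$ of
$\mu^0$ in the distance $d_{h^0}$. As $T$ is arbitrary, $\DD v^\nu(\tau_\nu)\strela\mu^0$ in $h^0$, and by the
tightness also in $h^\infty$. The measures $\DD v(\tau_\nu)$ and $\lan\DD v(\tau_\nu)\ran$ have the same
limit. This proves \eqref{A1} and \eqref{A2}.

Finally, let $\mu^\nu$ be a stationary measure. By Lemma~\ref{l_apr}, for any $R$ and $\tau$
$$
\int(\|u\|_m^k\wedge R)\,d\mu^\nu\le\int\big(C(1+e^{-c\tau}\|u\|_m^{k'})\wedge R\big)\,d\mu^\nu.
$$
Letting $\tau\to\infty$ and then $R\to\infty$ we get $\int\|u\|_m^k\,d\mu^\nu\le C$. So the argument above
applies to stationary solutions, and $\Psi\circ\mu^\nu\strela\mu^0$. \qed

\section{Appendix: the map $\Psi$ at large potentials}

This section does not use the previous ones, except for Theorem~\ref{t_psi}. As in \cite{KaP}, we rescale
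the period to 1; this changes $\Psi$ and the norms by constant factors. Potentials $p,q$ have zero mean,
$\|\cdot\|$ is the norm of $L_2(0,1)$, and $\hat p(n)=\int_0^1pe^{-2\pi inx}dx$.

\subsection{Formulas for the Birkhoff coordinates}

We recall the construction from \cite[Chapter~III and Appendix~D]{KaP}. Let $y_1,y_2$ be the fundamental
solutions of $-y''+py=\lambda y$, evaluated at $x=1$. Set $\Delta=y_1+y_2'$, $\Xi=y_1-y_2'$ and
$\dot\Delta=\p_\lambda\Delta$. For real $p$ the zeros of $\Delta^2-4$ are
$\lambda_0<\lambda_1\le\lambda_2<\lambda_3\le\dots$. The gap $G_n=[\lambda_{2n-1},\lambda_{2n}]$ has length
$\gamma_n$ and centre $c_n$. It contains one simple zero $\mu_n$ of $y_2$ and one simple zero $\dot\lambda_n$ of
$\dot\Delta$, and these two functions have no other zeros. Denote
$$
D_n=\tfrac14\gamma_n^2-(\lambda-c_n)^2,\qquad\chi_n=(\Delta^2-4)/D_n,\qquad
\ell_n(t)=c_n-\tfrac12\gamma_n\cos t,
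$$
and $[f]_n=\frac1\pi\int_0^\pi f(\ell_n(t))\,dt$. The function $\chi_n$ is positive on $G_n$. Since
$\Xi^2=\Delta^2-4$ at $\mu_n$, there is an angle $\alpha_n$ such that
$$
z_n^\pm:=c_n-\mu_n\pm i(-1)^{n-1}\frac{\Xi(\mu_n)}{\sqrt{\chi_n(\mu_n)}}
=\tfrac12\gamma_ne^{\pm i\alpha_n}.
$$
There are entire functions $\psi_n$ such that
\begin{equation}\label{psi}
\frac{\psi_n}{\dot\Delta}=\frac{{\rm const}}{\dot\lambda_n-\lambda}
\prod_{m\ne n}\frac{\sigma_m^n-\lambda}{\dot\lambda_m-\lambda},\qquad\sigma_m^n\in G_m,
\end{equation}
and the functions $f_{nk}=(-1)^{k-1}\psi_n/\sqrt{\chi_k}$ satisfy $[f_{nk}]_k=\delta_{nk}$. Let
$\kappa={\rm arcosh}\,|\Delta/2|$ on the gaps and on $G_0=(-\infty,\lambda_0]$. The actions and angles are
$$
I_n=\frac2\pi\int_{G_n}\kappa\,d\lambda,\qquad
\varphi_n=\sum_{k\ge1}\int_0^{\alpha_k}f_{nk}(\ell_k(t))\,dt.
$$
(The latter is the usual sum of integrals of $\psi_n/\sqrt{\Delta^2-4}$ from $\lambda_{2k-1}$ to $\mu_k$,
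after the substitution $\lambda=\ell_k(t)$.) Up to a constant factor of modulus one, $\Psi_n$ is one of the
two functions $\Psi_n^\pm=\sqrt{2I_n}\,e^{\pm i\varphi_n}$.

Let $\Upsilon(s)=\int_0^1(1+sx^2)^{-1/2}dx$. Then
$\kappa=\frac12\sqrt{\chi_nD_n}\,\Upsilon(\Delta^2/4-1)$ on $G_n$. Therefore
\begin{equation}\label{Psi}
\Psi_n^\pm=\xi_nz_n^\pm e^{\pm i\omega_n},\qquad
\xi_n^2=\frac2\pi\int_0^\pi\big(\sqrt{\chi_n}\,\Upsilon(\Delta^2/4-1)\big)(\ell_n(t))\sin^2t\,dt,
\end{equation}
where $\omega_n=\sum_k\omega_{nk}$ and $\omega_{nk}=\int_0^{\alpha_k}(f_{nk}(\ell_k(t))-\delta_{nk})\,dt$.

\subsection{Analytic extension}

\begin{proposition}\label{p_ext}
There is an absolute constant $C$ with the following property. Let $q$ be real and $\|q\|\le R$, $R\ge1$.
Then all $\Psi_n^\pm$ extend holomorphically to the complex ball $\|p-q\|<e^{-CR}$, where
$$
|\sqrt{\pi n}\,\Psi_n^\pm(p)-\hat p(\mp n)|\le e^{CR}/n.
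$$
\end{proposition}

\begin{proof}
We write $a\lesssim b$, or $a=O(b)$, if $|a|\le e^{CR}b$ with an absolute constant $C$.
\smallskip

{\bf Step 1.} {\it The real potential $q$.}
If $\|f\|=1$, then $|\int qf^2|\le R(1+2\|f'\|)^{1/2}$. So the minimax principle gives
$|\lambda_0|\le CR^{4/3}$ and
\begin{equation}\label{minmax}
|\lambda_{2n-1}-\pi^2n^2|+|\lambda_{2n}-\pi^2n^2|\le C(R\sqrt n+R^{4/3}).
\end{equation}
Hence in the complex $n$-neighbourhood of $[\lambda_{2n-2},\lambda_{2n+1}]$ we have
$|{\rm Im}\sqrt\lambda|\le CR$ and $n\lesssim1+|\sqrt\lambda|\lesssim n$. The Picard series for the
fundamental solutions \cite[Chapter~1]{PT} show that there
\begin{equation}\label{basic}
y_1,\ \ y_2',\ \ ny_2,\ \ y_1'/n\ =O(1)\qquad\text{for all complex $p$ with }\|p\|\le R+1.
\end{equation}
By Cauchy's inequality $\dot\Delta=O(1/n)$ in the $n/2$-neighbourhood. As $\Delta$ changes by 4 along the band
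$[\lambda_{2n-2},\lambda_{2n-1}]$, the length of this band is $\gtrsim n$. So
${\rm dist}(G_k,G_m)\gtrsim|k^2-m^2|$. Also $\lambda_{2n+1}-\lambda_{2n-2}\lesssim n$.

Consider the three functions
\begin{equation}\label{three}
\chi_n,\qquad\dot\Delta/(\lambda-\dot\lambda_n),\qquad y_2/(\lambda-\mu_n).
\end{equation}
They are entire of order $1/2$, and their zeros are real and lie outside
$(\lambda_{2n-2},\lambda_{2n+1})$. By Hadamard's factorisation the logarithms of their moduli are concave on this
interval. Each of the two bands adjacent to $G_n$ contains a zero of $\Delta$. At this zero
$|\chi_n|=4/|D_n|\gtrsim n^{-2}$, while the Wronskian identity gives $|y_1'y_2|=1+y_1^2\ge1$, so that
$|y_2|\gtrsim1/n$. By the mean value theorem each of these bands also contains a point where
$|\dot\Delta|\gtrsim1/n$. By the concavity, the moduli of all functions \eqref{three} are $\gtrsim n^{-2}$ on $G_n$.

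Let $U_n(r)$ be the complex $rn$-neighbourhood of $G_n(q)$. By the maximum principle the functions
\eqref{three} are $O(n^{-2})$ in $U_n(1/2)$. Using Cauchy's inequality we choose $\e=e^{-CR}$ such that in
$U_n(4\e)$ their moduli and ${\rm Re}\,\chi_n$ are $\gtrsim n^{-2}$, ${\rm Re}\,\Delta^2\ge3$, and
\begin{equation}\label{sep}
{\rm dist}(U_k(4\e),U_m(4\e))\gtrsim|k^2-m^2|.
\end{equation}
The contour $\Gamma_n=\p U_n(2\e)$ has length $O(n)$.
\smallskip

{\bf Step 2.} {\it Complex potentials.}
Call a family of holomorphic functions of $p$ on a ball $\|p-q\|<e^{-CR}$ {\it tame} if it is $O(1)$
uniformly in all parameters. On the ball of half the radius a tame family differs from its value at $q$ by
$O(\|p-q\|)$. So a lower bound $\gtrsim1$, valid at $q$, persists on a smaller ball whose radius has the same
form. We will shrink the ball in this way finitely many times.

By \eqref{basic} and Step~1, the moduli of $\Delta^2-4$, $n\dot\Delta$ and $ny_2$ stay $\gtrsim1$ in
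$U_n(4\e)\setminus U_n(\e)$. By Rouch\'e's theorem these functions have two, one and one zero in $U_n(\e)$.
So $c_n,\gamma_n^2,\dot\lambda_n,\mu_n$ are holomorphic in $p$, and for real $p$ they retain their meaning. By the
maximum principle $n^2\chi_n$ is tame in $U_n(3\e)$. So there ${\rm Re}\,\chi_n\gtrsim n^{-2}$, and also
${\rm Re}\,\Delta^2\ge2$. Hence $z_n^\pm/n$ is tame.

For $\zeta\in\Gamma_n$ let $S_n=\sqrt{-D_n(\zeta)}$ be the branch which is holomorphic outside the segment
$\ell_n([0,\pi])\subset U_n(\e)$ and behaves as $\zeta$ at infinity. Let $Z_n=\zeta-c_n+S_n$. Then
$|S_n|\ge\e n$, and $S_n/n$, $Z_n/n$ are tame. We have $\zeta-c_n=\frac12(Z_n+\gamma_n^2/(4Z_n))$. For $p=q$ this
implies that $|\zeta-c_n-\frac12\gamma_n\cos\arg Z_n|\le|Z_n|-\frac12\gamma_n$. So $|Z_n|-|z_n^\pm|\ge2\e n$
at $q$, and on a smaller ball
\begin{equation}\label{Zz}
|Z_n|-|z_n^\pm|\ge\e n.
\end{equation}
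Let $f$ be holomorphic in $U_n(3\e)$. Cauchy's formula and the expansion
$$
\frac1{\zeta-\ell_n(t)}=\frac1{S_n}\Big(1+2\sum_{j\ge1}\Big(\frac{-\gamma_n}{2Z_n}\Big)^j\cos jt\Big)
$$
give
\begin{equation}\label{c1}
[f]_n=\frac1{2\pi i}\oint_{\Gamma_n}\frac{f\,d\zeta}{S_n},\qquad
\frac2\pi\int_0^\pi f(\ell_n(t))\sin^2t\,dt=\frac1{\pi i}\oint_{\Gamma_n}\frac{f\,d\zeta}{Z_n},
\end{equation}
and, for real $p$,
\begin{equation}\label{c2}
\int_0^{\alpha_n}\big(f(\ell_n(t))-[f]_n\big)dt=\frac1{2\pi}\oint_{\Gamma_n}\frac f{S_n}
\Big(\log\Big(1+\frac{z_n^+}{Z_n}\Big)-\log\Big(1+\frac{z_n^-}{Z_n}\Big)\Big)d\zeta.
\end{equation}
By \eqref{c1}, $n\xi_n^2$ is tame. At $q$ it is $\gtrsim1$, since $\Upsilon(s)\ge(1+s)^{-1/2}$ for $s\ge0$. So
$\sqrt n\,\xi_n$ is tame.
\smallskip

{\bf Step 3.} {\it Asymptotics.} We claim that
\begin{equation}\label{asym}
z_n^\pm=\hat p(\mp n)+O(1/n),\qquad\sqrt{\pi n}\,\xi_n=1+O(1/n).
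\end{equation}
By Step~2 we may assume that $n\ge e^{CR}$ with a large $C$. Write $\lambda=s^2$. By \eqref{minmax} the disc
$|s-\pi n|\le1$ covers $U_n(4\e)$. As $\int p=0$, in this disc the Picard series give
\begin{gather*}
\Delta=2\cos s+O(n^{-2}),\qquad
\Xi=\frac1s\int_0^1p(x)\sin s(1-2x)\,dx+O(n^{-2}),\\
sy_2=\sin s+\frac1{2s}\int_0^1p(x)\cos s(1-2x)\,dx+O(n^{-2}).
\end{gather*}
On the boundary circle $\Delta^2-4=-4\sin^2s\,(1+O(n^{-2}))$. So the disc contains exactly two zeros of
$\Delta^2-4$, and
$$
c_n-\pi^2n^2=-\frac1{4\pi i}\oint\log\frac{4-\Delta^2}{4\sin^2s}\,d\lambda=O(1/n).
$$
The formula for $y_2$ first shows that $\sqrt{\mu_n}=\pi n+O(1/n)$. Substituting this back we get
$$
c_n-\mu_n=\int_0^1p\cos2\pi nx\,dx+O(\tfrac1n),\quad
(-1)^{n-1}\pi n\,\Xi(\mu_n)=\int_0^1p\sin2\pi nx\,dx+O(\tfrac1n).
$$
In particular $z_n^\pm=O(1)$ and $\gamma_n^2=4z_n^+z_n^-=O(1)$. Hence
$$
\chi_n=\frac{4\sin^2s}{(\lambda-\pi^2n^2)^2}\,(1+O(n^{-2}))
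$$
on the circle, and by the maximum principle also in the disc. Thus for $\lambda=\pi^2n^2+O(1)$ we have
$\chi_n=(\pi n)^{-2}(1+O(n^{-2}))$ and $\Delta^2-4=O(n^{-2})$. This applies to $\mu_n$ and $\ell_n(t)$, and
\eqref{asym} follows.
\smallskip

{\bf Step 4.} {\it The period matrix.} Set
$$
E_m=\frac{m\dot\Delta}{\dot\lambda_m-\lambda},\qquad F_{km}=\frac{(-1)^kE_m}{\sqrt{\chi_k}},\qquad
A_{km}=[F_{km}]_k.
$$
On $\Gamma_k$ we have $\dot\Delta/\sqrt{\chi_k}=O(1)$. So by \eqref{sep}
\begin{equation}\label{Fkm}
F_{km}=O\big((1+|k-m|)^{-1}\big)\quad\text{on }\Gamma_k.
\end{equation}
For real $p$, $\pi[(-1)^k\dot\Delta/\sqrt{\chi_k}]_k=\int_{G_k}\kappa'd\lambda=0$. By analyticity this mean value
vanishes for all $p$. So for $k\ne m$ we may subtract $(\dot\lambda_m-c_k)^{-1}$ from
$(\dot\lambda_m-\lambda)^{-1}$ in the definition of $A_{km}$. Then \eqref{c1} gives
\begin{equation}\label{Akm}
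A_{kk}=O(1),\qquad A_{km}\lesssim\frac{km}{(k^2-m^2)^2}\le\frac1{(k-m)^2}\quad(k\ne m).
\end{equation}
Thus $A(p)$ is a tame function with values in the bounded operators in $l_1$.

Let $p=q$. Then $A_{mm}>0$, and for $k\ne m$ an integration by parts gives
$$
A_{km}=\frac m\pi\int_{G_k}\frac{\kappa'\,d\lambda}{\dot\lambda_m-\lambda}
=-\frac m\pi\int_{G_k}\frac{\kappa\,d\lambda}{(\dot\lambda_m-\lambda)^2}\le0.
$$
Consider the branch of $\sqrt{\Delta^2-4}$ in the complement of $\bigcup_{k\ge0}G_k$ which is positive on the
upper side of $G_0$. Near $G_k$ it equals $-i(-1)^k\sqrt{\chi_k}\,S_k$. On the circles
$|\lambda|=\pi^2(j+\frac12)^2$, $j\to\infty$, the function $E_m/\sqrt{\Delta^2-4}$ decays as $|\lambda|^{-3/2}$.
So its integrals around all $G_k$, $k\ge0$, add up to zero. That is,
$$
\sum_{k\ge1}A_{km}=\frac m\pi\int_{G_0}\frac{\kappa\,d\lambda}{(\dot\lambda_m-\lambda)^2}\gtrsim1.
$$
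The last inequality holds since $\dot\lambda_m=O(m^2)$ and, by the Picard series,
$\kappa\ge\frac12|\lambda|^{1/2}$ for $\lambda\le-e^{CR}$. Therefore $A(q)=(1-P)\,{\rm diag}(A_{mm})$, where
$A_{mm}\gtrsim1$ and $\|P\|_{l_1\to l_1}\le1-e^{-CR}$. So $\|A(q)^{-1}\|=O(1)$, and on a smaller ball
$A(p)^{-1}$ is tame.

Let $x^n=(x_m^n)_{m\ge1}$ be the $n$-th column of $A(p)^{-1}$. By \eqref{Akm} the matrix
$A_{km}(m+N)/(k+N)$ differs from $A$ by an operator in $l_1$ with the norm
$$
\lesssim\sup_m\sum_{k\ne m}\frac1{|k-m|(k+N)}\le CN^{-1/2}.
$$
So for a suitable $N=e^{CR}$ its inverse also is $O(1)$. This matrix sends the vector $(x_m^n/(m+N))_m$ to a
vector of norm $1/(n+N)$. Hence
\begin{equation}\label{xn}
\sum_m|x_m^n|/m\lesssim1/n.
\end{equation}

{\bf Step 5.} {\it The angles.}
For real $p$ we have
\begin{equation}\label{fnk}
f_{nk}=\sum_mx_m^nF_{km}.
\end{equation}
Indeed, fix $p$ and $n$. The sequence $\gamma_m$ is bounded. So by \eqref{psi} the function
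$\lambda\psi_n/\dot\Delta$ is bounded on the contours $|\lambda|=\pi^2(j+\frac12)^2$ and
$|\sqrt\lambda-\pi j|=1$, uniformly in large $j$. Hence $\psi_n/\dot\Delta$ is the sum of its partial
fractions, and its residue at $\dot\lambda_m$ is at most ${\rm const}/m$. That is, $\psi_n=-\sum x_mE_m$ with
$x\in l_1$. The relations $[f_{nk}]_k=\delta_{nk}$ now mean that $x=x^n$.

Formulas \eqref{fnk} and \eqref{c2} extend $\omega_{nk}$ holomorphically. By \eqref{Zz} and \eqref{Fkm},
$$
\omega_{nk}\lesssim\frac{|z_k^+|+|z_k^-|}k\sum_m\frac{|x_m^n|}{1+|k-m|}.
$$
By \eqref{asym}, $\sum|z_k^\pm|^2=O(1)$. Also $\sum_kk^{-2}(1+|k-m|)^{-2}\le Cm^{-2}$. So the Cauchy--Schwarz
inequality and \eqref{xn} give $\sum_k|\omega_{nk}|\lesssim1/n$. Thus $n\omega_n$ is tame. It is real at $q$, so
on a smaller ball $|{\rm Im}\,\omega_n|\le1$ and $e^{\pm i\omega_n}=1+O(1/n)$. Together with \eqref{Psi} and
\eqref{asym} this proves the proposition.
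\end{proof}

\subsection{Proof of Theorem C}

Take $R=1+\|q\|$. By Proposition~\ref{p_ext} the maps $p\mapsto(\sqrt n\,\Psi_n^\pm(p))_n\in l_2$ are holomorphic
and $O(1)$ on a ball of radius $e^{-CR}$ around $q$. Cauchy's inequalities give the bounds for $d^k\Psi(q)$.
They also show that
$$
\sqrt{\pi n}\,d\Psi_n^\pm(q)w-\hat w(\mp n)=O(\|w\|/n).
$$
So for real $w$ and a suitable $N=e^{CR}$ the part of $w$ with frequencies $|n|>N$ has the norm at most
$C|d\Psi(q)w|_0+\frac12\|w\|$. The norm of the remaining part is at most $CN\|\p_x^{-1}w\|$. Since $\Psi$ is
symplectic,
$$
\|\p_x^{-1}w\|=\sup_{\|w'\|=1}(\p_x^{-1}w,w')\le C\|d\Psi(q)\|\,|d\Psi(q)w|_0.
$$
Hence $\|w\|\lesssim|d\Psi(q)w|_0$, which is the bound for $d\Psi^{-1}$. Higher derivatives of $\Psi^{-1}$ are
polynomial expressions in $d\Psi^{-1}$ and the derivatives of $\Psi$. This proves the first assertion.

For the second, let $q=a\cos4\pi x$, $a\to\infty$. This potential has period $1/2$. So $\gamma_1=0$, and
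$[\lambda_0,\lambda_3]$ is the lowest spectral band of the Mathieu operator. For large $a$ its length is at most
$e^{-c\sqrt a}$, see \cite[28.8.2]{DLMF}. At the two zeros of $\Delta$ in this band
$\chi_1\ge4(\lambda_3-\lambda_0)^{-2}$. By the concavity of $\log\chi_1$,
$$
\xi_1^2=\sqrt{\chi_1(c_1)}\ge2e^{c\sqrt a}.
$$
The eigenspace of the double eigenvalue $c_1$ has an orthonormal basis $f,\bar f$, where
$f(x+\frac12)=if(x)$. For real $w$, perturbation theory gives
$\gamma_1(q+tw)=2|t|\,|\int wf^2dx|+O(t^2)$ as $t\to0$. Since $|\Psi_1|=\xi_1\gamma_1/2$, we get
$$
|d\Psi_1(q)w|=\xi_1\Big|\int_0^1wf^2\,dx\Big|.
$$
The function $f^2$ has zero mean and $\|f^2\|\ge1$. So for $w={\rm Re}f^2$ or $w={\rm Im}f^2$ the last integral
has modulus at least $\frac12$. As $f''=(q-c_1)f$ and $|c_1|\le Ca$, each norm $\|w\|_m$ grows at most polynomially
in $a$. Therefore $\|d\Psi(q)\|_{H^m\to h^m}\ge e^{c'\sqrt a}$ for large $a$, while $\|q\|_m\le C_ma$. \qed

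\end{document}
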